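# Sharp Interior Lipschitz Estimates and Stress Concentration in Randomly Perforated Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the largest stress in a linearly elastic solid with random, overlapping holes of size $\varepsilon$, in every dimension $d\ge2$ and at every density in the supercritical phase of the solid. Up to powers of $\log|\log\varepsilon|$, the interior Lipschitz estimate holds uniformly down to the scale $\varepsilon|\log\varepsilon|^{1/(d-1)}$ and no further. At the scale of the holes, the largest stress is $|\log\varepsilon|^{d/(2(d-1))}$ times the applied stress, to the same precision. This exponent is $d$ times the one predicted from the largest crack. For $d\geq3$ it is attained by rare arrangements of holes that act as levers.

## 1 Introduction

The aim of this paper is to find how large the stress can be in an elastic body with random holes of size $\varepsilon$. We consider the operator
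$$\mathcal L_\varepsilon=-\operatorname{div}\big(A(x/\varepsilon)\nabla\big),\qquad x\in\varepsilon\omega\subset\mathbb R^d,\quad d\ge2 .$$
The tensor $A=\{a_{ij}^{\alpha\beta}\}$ is real, measurable and 1-periodic, and for symmetric matrices $\xi$,
$$a_{ij}^{\alpha\beta}=a_{ji}^{\beta\alpha}=a_{\alpha j}^{i\beta},\qquad \kappa_1|\xi|^2\le a_{ij}^{\alpha\beta}\xi_i^\alpha\xi_j^\beta\le\kappa_2|\xi|^2,\qquad \kappa_1>0.\tag{1.1}$$

The domain is random. Independently, each site of $\mathbb Z^d$ is *solid* with probability $p$ and *empty* otherwise, and
$$\omega=\mathbb R^d\setminus\bigcup_{z\text{ empty}}\big(z+[-2/3,2/3]^d\big).$$
Neighboring holes overlap, so they can form cracks of any size. The components of $\omega$ correspond to the nearest-neighbor clusters of solid sites. We assume only that $p_c<p<1$, where $p_c$ is the threshold of site percolation on $\mathbb Z^d$.

Let $e(u)$ be the symmetric part of $\nabla u$. The stress of a displacement $u_\varepsilon$ is
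$$\tau_\varepsilon=\mathbf 1_{\varepsilon\omega}\,A(x/\varepsilon)\,e(u_\varepsilon).$$
We call $u_\varepsilon\in H^1(B\cap\varepsilon\omega;\mathbb R^d)$ a weak solution in a ball $B$ if $\operatorname{div}\tau_\varepsilon=0$ in $B$ as a distribution. This means that $\mathcal L_\varepsilon u_\varepsilon=0$ in the solid and that the holes are free of traction. Set
$$\|f\|_{x,r}=\Big(r^{-d}\int_{B(x,r)}|f|^2\Big)^{1/2},\qquad r_\varepsilon=\varepsilon|\log\varepsilon|^{\frac1{d-1}},\qquad\lambda_\varepsilon=\log|\log\varepsilon| .$$

In the next three statements, $C$ depends only on $d,p,\kappa_1,\kappa_2$. The random number $\varepsilon_0$ is almost surely positive and does not depend on the solution.

**Theorem 1.1.** *Suppose $A$ satisfies (1.1) and $p_c<p<1$. If $\varepsilon<\varepsilon_0$, then every weak solution in $B(0,1)$ satisfies*
$$\|\tau_\varepsilon\|_{x,r}\le\Big\{C+\lambda_\varepsilon^{C}\Big(\frac{r_\varepsilon}{r}\Big)^{d/2}\Big\}\|\tau_\varepsilon\|_{0,1}$$
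*for all $x\in B(0,1/2)$ and $\varepsilon\le r\le1/4$.*

The second main result shows that this bound is attained, at all scales at once, by every solution whose energy is not concentrated in the outer part of the ball.

**Theorem 1.2.** *Under the same assumptions, let $\varepsilon<\varepsilon_0$ and let $u_\varepsilon$ be a weak solution in $B(0,1)$ with $\|\tau_\varepsilon\|_{0,1}\le\lambda_\varepsilon\|\tau_\varepsilon\|_{0,1/4}$. There is a point $x\in B(0,1/2)$ such that*
$$\|\tau_\varepsilon\|_{x,r}\ge\lambda_\varepsilon^{-C}\Big(\frac{r_\varepsilon}{r}\Big)^{d/2}\|\tau_\varepsilon\|_{0,1}\qquad\text{for all }\varepsilon\le r\le1/4 .$$

For a specimen under a uniform strain we obtain the following.

**Corollary 1.3.** *Let $E$ be a symmetric matrix. Let $u_\varepsilon$ minimize the elastic energy in $B(0,1)$ among displacements equal to $Ex$ on $\varepsilon\omega\setminus B(0,1)$. If $\varepsilon<\varepsilon_0$, then*
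$$\lambda_\varepsilon^{-C}|\log\varepsilon|^{\frac d{2(d-1)}}|E|\le\sup_{|x|<1/2}\|\tau_\varepsilon\|_{x,\varepsilon}\le\lambda_\varepsilon^{C}|\log\varepsilon|^{\frac d{2(d-1)}}|E| .$$

The exponent is $1$ in the plane and $3/4$ in space, whatever the density of holes. We do not determine the powers of $\lambda_\varepsilon$. Averaging at scale $\varepsilon$ is needed because the holes have corners. The estimates concern the stress, and not $\nabla u_\varepsilon$, because detached pieces of the solid rotate freely.

Uniform Lipschitz estimates in periodic homogenization go back to Avellaneda and Lin [5]. Russell [19] proved them for elasticity in domains with periodic, separated holes, using the scheme of [4, 3, 20]. In that setting the bound of Theorem 1.1 holds without its second term. For random holes, extension and Korn inequalities were studied by Heida [15]. For the scalar equation on a percolation cluster, Armstrong and Dario [2] proved a Lipschitz estimate above a random scale with a stretched exponential tail. This bounds the largest gradient by an unspecified power of $|\log\varepsilon|$. Bou-Rabee, Cooperman and Dario [8] showed that Lipschitz harmonic functions on the cluster are constant.

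The exponent itself is an old question in the statistical physics of fracture, since the largest stress fixes the load at which the first local failure occurs. Duxbury, Leath and Beale [12] argued heuristically, for fuse networks, that this load decays like a power of the logarithm of the sample size. See [6] for elastic networks and [1] for a survey. The largest crack has radius about $r_\varepsilon$, and the square-root singularity at its edge suggests the exponent $1/(2(d-1))$. Pairs of cracks joined by a small bridge were proposed as worse defects [12, 16]. To our knowledge the exponent had not been determined rigorously in any dimension. Corollary 1.3 says that in elasticity almost all the energy of a ball of radius $r_\varepsilon$ is focused, somewhere, into a single cell.

The proof has three parts. The first is an algebraic rate of homogenization, which gives the Lipschitz estimate above a large power of $|\log\varepsilon|$. It adapts known ideas: the coarse-graining of [2], and the sensitivity and hole-filling arguments of [14, 13].

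The second part gives the sharp upper bound. By the resampling argument of Moser and Tardos [17], the medium near every point can be made regular by changing $n\approx|\log\varepsilon|$ small blocks. Korn inequalities from the theory of fracture [10, 9] show that these blocks release an energy of at most about $n^{d/(d-1)}$.

The third part is a construction. We cut a slit and bridge it by chains of $d-2$ levers. The bridges are stiff enough that the load passes through the slit undisturbed, as in the Neumann sieve [11]. The levers then deliver their energy to a few cells. When $d=2$ there are no levers, and the defect is a bridged crack like those of [12, 16].

Section 2 collects preliminary results, and Section 3 proves the rate of homogenization. Theorem 1.1 is proved in Section 4. Theorem 1.2 and Corollary 1.3 are proved in Section 5.

## 2 Notation and Preliminaries

We rescale by $L=1/\varepsilon$, so that the sample is $B(0,L)$ and the stress is $\tau=\tau(u)=\mathbf 1_\omega Ae(u)$. Note that $|\tau|$ is comparable to $\mathbf 1_\omega|e(u)|$.

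We write $f\lesssim g$ for $f\le Cg$, with $C=C(d,p,\kappa_1,\kappa_2)$. Exponents in powers such as $\ell^C$ depend only on $d$. A *dyadic* number is a power of $2$. The letter $\Pi$ denotes a rigid motion, that is, an affine map with $e(\Pi)=0$. Fix a radial mollifier $\zeta\in C_0^\infty(B(0,1))$ and set $\zeta_r=r^{-d}\zeta(\cdot/r)$. We often use that the $L^2$ norm of an affine function on a ball is controlled by its norm on any subset of proportional measure.

All faces of holes that lie in a common hyperplane have the same orientation. Hence $\partial\omega$ is locally a Lipschitz graph in a diagonal direction, with finitely many possible shapes. There is therefore a linear extension operator $T$ with
$$\|Tf\|_{H^1(B(x,1))}\lesssim\|f\|_{H^1(\omega\cap B(x,2))}.$$
In particular, functions in $H^1(\omega)$ with compact support in $B$ are admissible test functions for solutions in $B$.

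For a solid site $z$, the cell $\omega_z=\omega\cap(z+(-\frac12,\frac12)^d)$ is star-shaped with respect to its core $z+(-\frac13,\frac13)^d$. These cells cover $\omega$ up to a null set, and the cells of adjacent solid sites are joined through their common face. Let $\Pi_zv$ be the $L^2$ projection of $v$ onto rigid motions on the core. Suppose $z$ and $z'$ are joined by a path of solid sites in $B(x,s)$, where $s\ge1$. Korn's inequality on consecutive pairs of cells gives
$$\|v-\Pi_{z'}v\|_{H^1(\omega_z)}+\|\Pi_zv-\Pi_{z'}v\|_{L^\infty(B(x,2s))}\lesssim s^C\|e(v)\|_{L^2(\omega\cap B(x,s+d))}.\tag{2.1}$$

For a bounded open set $U$, let $V_\omega(U)$ be the space of $w\in H^1(\omega)$ that vanish outside $U$. By Korn's second inequality on cells and compactness, $e(V_\omega(U))$ is closed in $L^2(\omega)$. Thus the minimization problems below have solutions, and their strains are unique.

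Call a pair $(z,s)\in\mathbb Z^d\times\mathbb N$ *regular* if both of the following hold:

- $B(z,s)$ contains a solid path of diameter at least $s/2$.
- Any two solid paths in $B(z,10s)$ of diameter at least $s/10$ are joined by a solid path in $B(z,20s)$.

The next lemma is the standard local uniqueness estimate of supercritical percolation; see [18].

**Lemma 2.1.** *If $p>p_c$, then $\mathbb P\{(z,s)\text{ is not regular}\}\le Ce^{-cs}$.*

A *scale function* is a $\frac1{100}$-Lipschitz function $\varrho\ge100d$ on $\mathbb R^d$. Given one, choose a maximal family of lattice points $x_i$ for which the balls $B(x_i,\varrho_i/4)$ are disjoint, where $\varrho_i=\varrho(x_i)$. The balls $B_i=B(x_i,\varrho_i)$ cover $\mathbb R^d$, and the balls $30B_i$ have bounded overlap. Fix a partition of unity $\eta_i\in C_0^\infty(2B_i)$ with $|\nabla\eta_i|\lesssim1/\varrho_i$.

Suppose the pairs $(x_i,\lceil\varrho_i\rceil)$ are regular. Choose a site $z_i$ on a path given by the first condition, and set
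$$\bar v=\sum_i\eta_i\,\Pi_{z_i}v .$$
If $2B_i$ meets $2B_j$, the second condition joins $z_i$ to $z_j$. Since $\sum_j\nabla\eta_j=0$, estimate (2.1) gives
$$\|e(\bar v)\|_{L^\infty(2B_i)}\lesssim\varrho_i^C\|e(v)\|_{L^2(\omega\cap30B_i)}.\tag{2.2}$$

For an integer $\ell\ge100d$, we say that $\omega$ is *$\ell$-regular in $U$* if $(z,\ell)$ is regular for every site within distance $100\ell$ of $U$. A component of $\omega$ is *small* if its diameter is at most $\ell$.

**Lemma 2.2.** *Suppose $\omega$ is $\ell$-regular in $U$. There is a linear operator $P$, with values in $H^1_{\rm loc}(U)$, such that $Pv$ near $x$ depends only on $\omega$ and $v$ in $B(x,100\ell)$, and*
$$\|e(Pv)\|_{L^2(B(x,1))}\lesssim\ell^C\|e(v)\|_{L^2(\omega\cap B(x,100\ell))}.\tag{2.3}$$
*The difference $Pv-v$ is rigid on each small component and vanishes on the rest of $\omega$. In particular, $e(Pv)=e(v)$ on $\omega$.*

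*Proof.* Take $\varrho\equiv\ell$. On each small component, choose a site $z$ and set $v'=v-\Pi_zv+\Pi_z\bar v$. Elsewhere on $\omega$ set $v'=v$.

A site near $2B_i$ whose component is not small starts a path of diameter at least $\ell/10$, so it is joined to $z_i$. Hence (2.1) bounds $v'-\bar v$ in $H^1$ of its cell by $\ell^C$ times the local strain of $v$. On a small component, the same bound follows from (2.1) for $v-\Pi_zv$, and from (2.2) and Korn's inequality for $\bar v-\Pi_z\bar v$. Set $Pv=\bar v+T(v'-\bar v)$. ∎

The following inequality is due to Chambolle, Conti and Francfort [10]; see also [9, Theorem 1.1]. We use it only for functions that are piecewise $H^1$ on a grid of cubes.

**Lemma 2.3.** *Let $B$ be a ball of radius $s$, and let $v\in SBD^2(B)$ have jump set $J$. There are a rigid motion $\Pi$ and a set $Z\subset B$ with*
$$|Z|\le Cs\,\mathcal H^{d-1}(J),\qquad\|v-\Pi\|_{L^2(B\setminus Z)}\le Cs\|e(v)\|_{L^2(B)} .$$

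The next lemma is a consequence of [7, Theorem 2].

**Lemma 2.4.** *Let $X$ be a function of finitely many sites. Let $X^z$ be its value after the state of $z$ is reversed, and set $V=\sum_z(X^z-X)^2$. For $q\ge2$,*
$$\|X-\mathbb EX\|_{L^q(\mathbb P)}\le C\sqrt q\,\|\sqrt V\|_{L^q(\mathbb P)}.$$

The last lemma uses the resampling table of [17].

**Lemma 2.5.** *Let finitely many events $\mathcal E_i$ depend on finite sets of sites $S_i$, with $\sum_i\mathbb P(\mathcal E_i)\le1/e$. With probability at least $1-e^{-n}$, the configuration can be changed on the union of fewer than $n$ of the sets $S_i$ so that no $\mathcal E_i$ occurs.*

*Proof.* Give each site an infinite list of independent samples, beginning with its actual state. While some event occurs, take the first such $\mathcal E_i$ and move each site of $S_i$ to its next sample.

Fix a sequence $i_1,\dots,i_n$. It determines which samples are tested at each step. These sets of samples are disjoint, because tested samples are discarded. So the procedure begins with this sequence with probability at most $\prod_k\mathbb P(\mathcal E_{i_k})$. Summing over sequences, it lasts $n$ steps with probability at most $e^{-n}$. ∎

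## 3 Convergence Rates for the Averaged Stress

In this section we show that local averages of stress and strain obey a deterministic linear law. The tensor in this law is allowed to depend on the averaging scale.

Given a constant tensor $\widehat A_m$ and $\alpha>0$, call $(z,m)$ *good* if
$$\big|\zeta_m*\big(\tau(u)-\widehat A_me(u)\big)(x)\big|\le m^{-\alpha}\|e(u)\|_{z,3m}\tag{3.1}$$
whenever $|x-z|_\infty\le\frac12$, $u\in H^1(B(z,3m))$ and $\operatorname{div}\tau(u)=0$ in $B(z,3m)$. Here $u$ is defined in the holes as well. This event depends only on the sites in $B(z,4m)$.

**Theorem 3.1.** *There is $\alpha\in(0,1)$ with the following property. For each large dyadic $m$ there is a deterministic tensor $\widehat A_m$, satisfying (1.1) with constants independent of $m$, such that*
$$\mathbb P\{(z,m)\text{ is not good}\}\le\exp(-m^\alpha).$$

We may take $z=0$. Let $\omega^\#$ be the $8m$-periodic configuration that agrees with $\omega$ on the sites of $[-4m,4m)^d$. For $m^{-1/4}\le\mu\le1$, fill its holes with a soft material: set $A_\mu=A$ in $\omega^\#$ and $A_\mu=\mu A$ elsewhere. It is essential that the constant in the next lemma does not depend on $\mu$.

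**Lemma 3.2.** *With probability at least $1-\exp(-m^c)$, for all $x$, all $r\in[m^{1/2},4m]$ and all $v\in H^1_{\rm loc}(\mathbb R^d)$,*
$$\inf_\Pi\int_{B(x,2r)\setminus B(x,r)}|v-\Pi|^2\lesssim r^2\int_{B(x,3r)\setminus B(x,r/2)}A_\mu e(v):e(v).$$

*Proof.* Let $\ell=m^{\gamma}$, where $\gamma=\gamma(d)>0$ is small. Define
$$\varrho(x)=\max\Big\{100d,\ \sup\Big(2s-\frac{|x-z|}{100}\Big)\Big\},$$
where the supremum runs over the irregular pairs $(z,s)$ of $\omega^\#$ with $s\le\ell$. By Lemma 2.1 we may assume that no such pair has $s\ge\ell/8$. Then $\varrho\le\ell/4$. Each $(x_i,\lceil\varrho_i\rceil)$ is regular, since otherwise $\varrho(x_i)\ge2\varrho_i$.

Let $n_s$ count the irregular pairs $(z,s)$ with $z$ in a given ball of radius $r_1=m^{1/2}$. One site changes $n_s$ by at most $Cs^d$. By the bounded differences inequality, outside an event of probability $\exp(-m^c)$,
$$n_s\lesssim e^{-cs}r_1^d+r_1^{d-1/2}$$
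for all $s\le\ell$ and all such balls centered at sites. A pair $(z,s)$ affects $\varrho$ only in $B(z,200s)$. So for any fixed exponent $C'=C'(d)$, and $\gamma$ small enough,
$$\int_{B(x,3r)}\varrho^{C'}\lesssim r^d\qquad\text{for }r\ge r_1 .$$

Let $\mathcal A\subset\mathcal A'$ be the two annuli in the statement, and let $q=2d/(d+1)$. By (2.2) and Hölder's inequality,
$$\|e(\bar v)\|_{L^q(\mathcal A)}\lesssim\Big(\int_{B(x,3r)}\varrho^{C'}\Big)^{\frac1q-\frac12}\|e(v)\|_{L^2(\omega^\#\cap\mathcal A')}\lesssim r^{\frac dq-\frac d2}\|e(v)\|_{L^2(\omega^\#\cap\mathcal A')}.$$
The Korn and Sobolev inequalities on $\mathcal A$ now give the desired bound for $\bar v-\Pi$. Finally, Korn's inequality on the balls $2B_i$ gives
$$\|v-\bar v\|_{L^2(\mathcal A)}^2\lesssim\ell^C\|e(v)\|^2_{L^2(\mathcal A')}\lesssim\ell^C\mu^{-1}\int_{\mathcal A'}A_\mu e(v):e(v),$$
and $\ell^C\mu^{-1}\le m\le r^2$. ∎

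*Proof of Theorem 3.1.* For symmetric $E$, let $\phi$ be the $8m$-periodic solution of mean zero to $\operatorname{div}A_\mu(E+e(\phi))=0$. Set $g=E+e(\phi)$ and $\sigma=A_\mu g$. Define $\widehat A_mE$ as the expectation of the mean of $\sigma$ over a period. This tensor is symmetric, and $E:\widehat A_mE$ is the expected mean of $A_\mu g:g$. That mean is at most $\kappa_2|E|^2$. From now on $|E|=1$.

*Step 1: ellipticity and decay of energy.* Work on the event of Lemma 3.2, and let $\psi=Ex+\phi$. Since $\psi(x+8me_i)-\psi(x)=8mEe_i$, the function $\psi$ is at $L^2$ distance at least $cm^{1+d/2}$ from rigid motions on $B(0,8m)\setminus B(0,4m)$. Indeed, this annulus contains a ball of radius $m/4$ together with its translate by $8me_i$, for each $i$. Lemma 3.2 then bounds the mean energy from below. Hence $\widehat A_m$ is uniformly elliptic.

Let $I(r)=\int_{B(x,r)}A_\mu g:g$. Test the equation with $\chi(\psi-\Pi)$, where $\chi$ is a cut-off between $B(x,r)$ and $B(x,2r)$. Lemma 3.2 gives
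$$I(r/2)\lesssim I(3r)-I(r/2).$$
Iterating from $r=m^{1/2}$ to $r\approx m$, we find $\beta\in(0,1)$, independent of $\mu$, such that
$$\max_z\|g\|_{L^2(Q_z)}^2\lesssim\mu^{-1}m^{d-\beta},\qquad Q_z=z+[-2/3,2/3]^d.\tag{3.2}$$
We now fix $\mu=m^{-\beta/(20d)}$ and a dyadic $s\approx m^{1-\beta/(4d)}$.

*Step 2: concentration.* Divide the period into lattice cubes of side $s$. Let $X$ be the average over one cube of a component of $g$ or of $\sigma$. By stationarity, $\mathbb EX$ is the corresponding component of $E$ or of $\widehat A_mE$. We can write $X=\int G:g$ with $G$ symmetric and $\|G\|_{L^2}\lesssim s^{-d/2}$. Let $w$ be the periodic solution of $\operatorname{div}(A_\mu e(w)-G)=0$, so that $\|e(w)\|_{L^2}\lesssim\mu^{-1}s^{-d/2}$.

Reversing the site $z$ changes $A_\mu$ by a bounded tensor $A'$ supported in $Q_z$. Let $g^z$ be the new field. The energy estimate gives $\|g^z\|_{L^2(Q_z)}\lesssim\mu^{-1}\|g\|_{L^2(Q_z)}$. Moreover,
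$$\int G:(g^z-g)=\int A_\mu e(w):(g^z-g)=-\int A'g^z:e(w).$$
When $X$ is an average of $\sigma$, the change of $G$ adds a term at most $Cs^{-d}\int|g^z|$, integrated over the part of $Q_z$ in the cube. Summing the squares over $z$, we obtain
$$V\lesssim\mu^{-4}s^{-d}\max_z\|g\|^2_{L^2(Q_z)}.$$

By (3.2), $V\lesssim m^{-\beta/2}$ outside an event of probability $\exp(-m^c)$. We always have $V\le m^C$. Apply Lemma 2.4 with $q$ a small power of $m$. It follows that all these averages lie within $m^{-\beta/8}$ of their expectations, outside an event of probability $\exp(-m^{c'})$.

Assume this for $E$ in a basis. By Poincaré's inequality on the cubes, for $f\in H^1_0(B(0,3m))$,
$$\Big|\int(\sigma-\widehat A_mE):f\Big|\lesssim m^{d}\big(s\|\nabla f\|_{0,3m}+m^{-\beta/8}\|f\|_{0,3m}\big).\tag{3.3}$$
The same argument bounds the periodic $H^{-1}$ norm of $e(\phi)$. By Fourier series, this norm controls $\phi$ in $L^2$. Thus
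$$\|\phi\|_{0,3m}\lesssim s\mu^{-1/2}+m^{1-\beta/8}.\tag{3.4}$$

*Step 3: conclusion.* Let $u$ and $x$ be as in (3.1), and put $\chi=\zeta_m(x-\cdot)$. Subtracting a rigid motion, we may assume
$$m^{-1}\|u\|_{0,3m}+\|\nabla u\|_{0,3m}\lesssim\|e(u)\|_{0,3m}.$$
Test $\operatorname{div}\tau=0$ with $\chi\phi$, and test $\operatorname{div}(\sigma-\widehat A_mE)=0$ with $\chi u$. This gives
$$\int\chi\,(\tau-\widehat A_me(u)):E=\int\tau:(\phi\otimes\nabla\chi)-\int(\sigma-\widehat A_mE):(u\otimes\nabla\chi)-\mu\int_{\mathbb R^d\setminus\omega}\chi\,Ag:e(u).$$
The first two terms are bounded by (3.4) and (3.3). The last is at most $C\mu^{1/2}\|e(u)\|_{0,3m}$, by the energy bound for $g$. The total is at most $Cm^{-\beta/(40d)}\|e(u)\|_{0,3m}$. The theorem follows for small $\alpha$. ∎

## 4 Interior Lipschitz Estimate

We begin with a deterministic lemma that follows the iteration of [4, 3, 20]. It also tracks the averaged stress, which is needed in Section 5.

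**Lemma 4.1.** *There are constants $K$ and $\delta_0>0$ with the following property. Let $r_0\le R$ be dyadic, and let $\omega$ be $\ell$-regular in $B(x,8R)$. Suppose that for each dyadic $r\in[r_0,R]$ there is a dyadic $m(r)\in[\ell,r^{1/2}]$ such that $(z,m(r))$ is good for all $z\in B(x,8R)$. Suppose also that*
$$\delta:=\ell^K\sum_rm(r)^{-\alpha}\le\delta_0 .$$
*Let $u$ be a weak solution in $B(x,8R)$, and set $F=\|\tau\|_{x,8R}$. Then for dyadic $r_0\le r\le\rho\le R$,*
$$\|\tau\|_{x,r}\lesssim F,\tag{4.1}$$
$$|\zeta_r*\tau(x)-\zeta_\rho*\tau(x)|\lesssim\big((\rho/R)^{1/2}+\delta\big)F,\tag{4.2}$$
$$\|\tau\|_{x,\rho/2}\lesssim|\zeta_\rho*\tau(x)|+\big((\rho/R)^{1/2}+\delta\big)F.\tag{4.3}$$

*Proof.* Replace $u$ by $Pu$, and omit the center $x$ from the norms. Define
$$\Phi(r)=\frac1r\inf_\Pi\|u-\Pi\|_r,\qquad H(r)=\frac1r\inf_{l\text{ affine}}\|u-l\|_r .$$
Let $E_r$ be the strain of the minimizing affine map. Then $\Phi(r)$ is comparable to $H(r)+|E_r|$, and $|E_r-E_{r/2}|\lesssim H(r)$. Caccioppoli's inequality gives $\|\tau\|_{r/2}\lesssim\Phi(r)$.

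Fix $r$, and write $m=m(r)$, $\delta_r=\ell^Km^{-\alpha}$ and $u_m=\zeta_m*u$. By (3.1), (2.3) and Korn's inequality, in $B(x,r)$ we have
$$\widehat A_me(u_m)=\zeta_m*\tau+f,\qquad\|f\|_r+r^{-1}\|u-u_m\|_r\lesssim\delta_r\|\tau\|_{4r},\tag{4.4}$$
provided $K$ is large. With Korn's inequality for $u_m$, this yields $\Phi(R)\lesssim F$, with no loss of a power of $\ell$.

Let $v$ solve $\operatorname{div}\widehat A_me(v)=0$ in $B(x,r)$, with $v=u_m$ on the boundary. Since $\zeta_m*\tau$ is divergence free, (4.4) gives $\|u-v\|_r\lesssim r\delta_r\|\tau\|_{4r}$. By interior estimates for $v$, there is a fixed small dyadic $\theta$ such that
$$H(\theta r)\le\theta^{1/2}H(r)+C\delta_r\Phi(8r)\qquad(r_0\le r\le R/8).$$
Let $\Phi_*$ be the maximum of $\Phi$ over dyadic radii in $[r_0,R]$. Iterating and summing,
$$\sum_{r_0\le r\le\rho}H(r)\lesssim(\rho/R)^{1/2}F+\delta\Phi_* .\tag{4.5}$$
Taking $\rho=R$ gives $\Phi_*\lesssim F+\delta\Phi_*$. So $\Phi_*\lesssim F$ when $\delta_0$ is small, which proves (4.1).

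Now convolve (4.4) with $\zeta_{r'}$, where $r'=r$ or $r'=r/2$. Integrate by parts in the strain term, and use $|\zeta_{r'}-\zeta_{r'}*\zeta_m|\lesssim mr^{-d-1}$. We obtain
$$|\zeta_{r'}*\tau(x)-\widehat A_mE_r|\lesssim H(r)+\delta_rF .$$
Subtracting the two cases and summing with (4.5) proves (4.2). The case $r'=r=\rho$, together with the ellipticity of $\widehat A_m$, proves (4.3). ∎

To go below the scales covered by this lemma, we need to measure the effect of a defect. Call a compact set $D$ *removable, with constant $\Lambda\ge1$ and envelope $D^*\supset D$*, if the following holds. For every $v\in H^1(\mathbb R^d\setminus D)$ there is $v^*\in H^1(\mathbb R^d)$ with
$$v^*=v\text{ outside }D^*,\qquad\|e(v^*)\|_{L^2(\mathbb R^d)}\le\Lambda\|e(v)\|_{L^2(\mathbb R^d\setminus D)}.$$

**Lemma 4.2.** *There is $\theta_0=\theta_0(d)>0$ with the following property. Let $\varrho$ be a scale function and $I=\{i:10B_i\cap D\ne\emptyset\}$. Suppose that for each $v$ there are rigid motions $\Pi_i$ and sets $G_i\subset4B_i\setminus D$, $i\in I$, such that*
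$$|4B_i\setminus G_i|\le\theta_0|B_i|,\qquad\sum_{i\in I}\varrho_i^{-2}\|v-\Pi_i\|^2_{L^2(G_i)}\le\Lambda^2\|e(v)\|_{L^2(\mathbb R^d\setminus D)}^2 .$$
*Then $D$ is removable, with constant $C(1+\Lambda)$ and envelope $\bigcup_{i\in I}2B_i$.*

*Proof.* Set $v_i=\Pi_i$ for $i\in I$ and $v_i=v$ otherwise, and let $v^*=\sum\eta_iv_i$. It suffices to bound $\varrho_i^{-1}\|v_i-v_j\|_{L^2(2B_i\cap2B_j)}$ in $\ell^2$ over intersecting pairs.

If $i,j\in I$, then $|G_i\cap G_j|\gtrsim|B_i|$. So $\Pi_i-\Pi_j$ is controlled by $v-\Pi_i$ on $G_i$ and $v-\Pi_j$ on $G_j$. If $i\in I$ and $j\notin I$, then $4B_i\subset10B_j$, and this larger ball misses $D$. Korn's inequality there gives a rigid motion close to $v$, which we compare with $\Pi_i$ on $G_i$. Summing with bounded overlap proves the lemma. ∎

The next lemma is the source of the exponent in Theorem 1.1. It is a version of the approximation theorem of [9] in which the exceptional set does not depend on $v$.

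**Lemma 4.3.** *A union $D$ of $n$ cubes from a grid of side $m$ is removable with constant $C$. Its envelope lies within distance $Cmn$ of $D$. For $r_0\ge m$, the $r_0$-neighborhood of the envelope has volume at most $Cr_0^dn^{d/(d-1)}$.*

*Proof.* By scaling, assume $m=1$. Fix a small $\theta>0$. Call $(y,s)$ *dense* if $s\ge1$ and at least $\theta s^{d-1}$ of the cubes meet $B(y,4s)$. Dense pairs have $s\lesssim n^{1/(d-1)}$. Define
$$\varrho(x)=\max\Big\{100d,\ \sup_{(y,s)\text{ dense}}\Big(2s-\frac{|x-y|}{100}\Big)\Big\}.$$
No pair $(x_i,\varrho_i)$ is dense, since otherwise $\varrho(x_i)\ge2\varrho_i$.

Extend $v$ by zero in $D$. Its jump set in $4B_i$ has measure at most $C\theta\varrho_i^{d-1}$, and $|D\cap4B_i|\le\theta\varrho_i^d$. For small $\theta$, Lemma 2.3 verifies the hypothesis of Lemma 4.2 with $\Lambda\lesssim1$.

Each $2B_i$ with $i\in I$ lies in $B(y,Cs)$ for some dense pair. Indeed, this follows from the definition of $\varrho$ if $\varrho_i>100d$. Otherwise take $y\in D$ and $s=1$. By Vitali's lemma, the envelope is covered by balls $B(y_j,Cs_j)$ for which the $B(y_j,4s_j)$ are disjoint. Therefore
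$$\sum_js_j^{d-1}\lesssim n,\qquad\text{and hence}\qquad\sum_js_j^d\lesssim n^{d/(d-1)}.$$
Since $s_j\ge1$, the volume bound follows. ∎

**Parameters.** Let $N=\log L$ and $\lambda=\log N$. We assume throughout that $L$ is large. The events $\mathcal G_1,\mathcal G_2,\mathcal G_3$ below are defined for dyadic $L$, and each fails with probability at most $C/L$. Each also serves for all sample sizes in $(L/2,L]$, with harmless changes of constants. The Borel–Cantelli lemma then provides $\varepsilon_0$.

Let $\mathcal G_1$ be the event that $\omega$ is $\lceil N^2\rceil$-regular in $B(0,2L)$, and that $(z,m)$ is good for all $z\in B(0,2L)$ and all dyadic $m\in[N^{K_1},L]$. Lemma 2.1 and Theorem 3.1 give the required probability if $K_1\ge5$ is large. Choose a dyadic $R_0\in[4N^{2K_1},8N^{2K_1})$.

On $\mathcal G_1$, Lemma 4.1 applies at every $x\in B(0,3L/4)$. We take $r_0=R_0$, a dyadic $R\in(L/100,L/50]$, and $m(r)$ the largest dyadic number not exceeding $r^{1/2}$. For large $K_1$ this gives $\delta\le1/N$. Normalizing $\|\tau\|_{0,L}=1$, we have
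$$\|\tau\|_{x,r}\lesssim1\qquad\text{for }x\in B(0,3L/4),\quad R_0\le r\le L/4.\tag{4.6}$$

For the smaller scales, set
$$R_1=R_0^2,\qquad R_2=R_0^3,\qquad\ell=\lceil\lambda^2\rceil,\qquad m\approx\lambda^{K_2}\text{ dyadic},\qquad r_0=m^2 .$$
Choose $K_2$ so large that $m\ge1000\ell$, $m^\alpha\ge\lambda^2$, and $\ell^Km^{-\alpha}\log_2R_1\le\lambda^{-2}$. Call a configuration *perfect near $x$* if $(z,\ell)$ is regular and $(z,m)$ is good for every $z\in B(x,3R_2)$. Since $R_2\le e^{C\lambda}$, the probabilities of all the individual failures add up to less than $1/e$.

**Lemma 4.4.** *Assume $\mathcal G_1$, and let $u$ be a weak solution in $B(0,L)$ with $\|\tau\|_{0,L}=1$. Let $x\in B(0,3L/5)$, let $U=B(x,\rho)$ with $R_2/2\le\rho\le R_2$, and let $\omega'$ be perfect near $x$.*

*Suppose $D$ contains the $200\ell$-neighborhood of $(\omega\triangle\omega')\cap B(x,\rho+2R_1)$. Suppose $D$ is removable with constant $\Lambda$ and envelope $D^*\subset B(x,\rho-2R_1)$. Let $\Delta$ be the volume of the $r_0$-neighborhood of $D^*$, and assume $\Lambda^2\Delta\le N^5$.*

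*Then there is a weak solution $u_0$ in $U$ for the configuration $\omega'$ whose stress $\tau_0$ satisfies*
$$\|\tau-\tau_0\|_{L^2(U)}\lesssim\ell^C\Lambda\Delta^{1/2},\tag{4.7}$$
$$\|\tau_0\|_{y,r}\lesssim1\qquad\text{for }y\in B(x,\rho-R_1),\quad r_0\le r\le R_1.\tag{4.8}$$

*Proof.* Let $\chi$ be smooth, equal to $1$ outside $D$, and zero near $(\omega\triangle\omega')\cap U$. Let $u_0$ minimize the energy of $\omega'\cap U$ in the class $\chi u+V_{\omega'}(U)$. Let $P'$ be the operator of Lemma 2.2 for $\omega'$, and set $v_0=P'u_0$ in $B(x,\rho+R_1)$.

Near $\partial U$ the two configurations agree. Just outside $U$, the function $u-v_0$ vanishes on $\omega$, except that it is rigid on small components. Subtracting these rigid motions changes no strain. So there is $w\in V_\omega(U)$ with
$$e(w)=e(u)-e(v_0)\quad\text{on }\omega\cap U .$$

By locality, $P'w$ is defined outside $D$, where we extend it by zero beyond $B(x,\rho+R_1)$. Removability gives $v^*\in H^1(\mathbb R^d)$ with
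$$e(v^*)=e(w)\text{ on }\omega\cap U\setminus D^*,\qquad\|e(v^*)\|_{L^2}\lesssim\ell^C\Lambda\|e(w)\|_{L^2(\omega)} .$$
After the same adjustment on small components, $v^*$ is a test function for $u_0$. Using the equations for both $u$ and $u_0$,
$$\int_{\omega\cap U} Ae(w):e(w)=\int_{\omega'\cap U}Ae(v_0):e(v^*)-\int_{\omega\cap U} Ae(v_0):e(w).$$
The integrands on the right cancel outside $D^*$. Hence
$$\|e(w)\|_{L^2(\omega)}\lesssim\ell^C\Lambda\|e(v_0)\|_{L^2(D^*)}.$$

Let $X=\|\tau-\tau_0\|_{L^2(U)}$. We have $\tau-\tau_0=\mathbf 1_\omega Ae(w)+(\mathbf 1_\omega-\mathbf 1_{\omega'})Ae(v_0)$. Cover $D^*$ by balls of radius $r_0$ and use (2.3) to get
$$X\lesssim\ell^C\Lambda\Delta^{1/2}\sup_{y\in D^*}\|\tau_0\|_{y,2r_0}.$$

Lemma 4.1 applies to $u_0$ in $B(y,R_1)$, with $m(r)\equiv m$ and $\delta\le\lambda^{-2}$. With (4.6), it gives
$$\|\tau_0\|_{y,r}\lesssim\|\tau_0\|_{y,R_1}\lesssim1+R_1^{-d/2}X$$
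for $y$ and $r$ as in (4.8). Since $R_1\ge N^{20}$, the term containing $X$ can be absorbed. This proves both estimates. ∎

*Proof of Theorem 1.1.* Let $\mathcal G_2$ be the following event. For every site $x\in B(0,L)$, the configuration can be made perfect near $x$ by changing it in at most $\lceil(d+2)N\rceil$ balls of radius $4m$. By Lemma 2.5 and a union bound, $\mathcal G_2$ fails with probability at most $C/L$.

Assume $\mathcal G_1\cap\mathcal G_2$ and $\|\tau\|_{0,L}=1$. It suffices to consider balls centered at a site $x\in B(0,3L/5)$. Let $\omega'$ be the repaired configuration. The $200\ell$-neighborhood of $\omega\triangle\omega'$ is covered by $CN$ grid cubes of side $m$. Since $R_2\gg NR_1$, there is $\rho\in[R_2/2,R_2]$ such that no such cube lies within $3R_1$ of $\partial B(x,\rho)$. Let $D$ be the union of the cubes inside this sphere.

By Lemma 4.3, Lemma 4.4 applies with $\Lambda\lesssim1$ and $\Delta\lesssim r_0^dN^{d/(d-1)}$. For $r_0\le r\le R_1$ it gives
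$$\|\tau\|_{x,r}\le\|\tau_0\|_{x,r}+r^{-d/2}\|\tau-\tau_0\|_{L^2(U)}\le C+\lambda^Cr^{-d/2}N^{\frac d{2(d-1)}} .$$
Radii $1\le r<r_0$ reduce to $r=r_0$, at the cost of a power of $\lambda$. Radii $r>R_1$ are covered by (4.6). Rescaling completes the proof. ∎

## 5 Stress Concentration

In this section we construct the defect that attains the bound of Theorem 1.1.

Let $\mathcal N$ consist of the unit vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i\ne j$. Every symmetric matrix $\sigma$ satisfies $|\sigma|\lesssim\max_{\nu\in\mathcal N}|\nu\cdot\sigma\nu|$. For each $\nu\in\mathcal N$, fix an orthonormal frame whose last vector is $\nu$. We write points in this frame as $(x_1,x',x_d)$, with $x'\in\mathbb R^k$ and $k=d-2$. Let $Q(y,r)$ be the open cube of center $y$ and half-side $r$ in this frame. Set
$$a=c_0N^{1/(d-1)},\qquad h=a\lambda^{-K_3},\qquad b=h^{1/2},\qquad t=300\ell .$$
The small constant $c_0$ and the large constant $K_3$ are chosen below. Note that $h$ exceeds every fixed power of $\lambda$ when $L$ is large.

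**The defect.** Begin with the slit
$$\Sigma_0=\{x_d=0,\ |(x_1,x')|_\infty\le a\}.$$
At each point $c\in4dh\,\mathbb Z^{d-1}\times\{0\}$ with $|c|_\infty\le a-dh$ we place a *device*. The device at $c=0$ has $k$ *levers*, which are the boxes
$$K_j=(jh,(j+1)h)\times(0,h)^k\times(-h,0),\qquad0\le j<k .$$
We call $\{x_d>0\}$ the *top*. The part of $\{x_d<0\}$ outside all levers is the *base*, and we regard it as body number $-1$.

The device has the following *axes*, on each of which $x'$ ranges over $[h/4,3h/4]^k$:

- For $0\le j<k$, the axis $Y_j=\{x_1=jh,\ x_d=-10t\}$ lies between bodies $j-1$ and $j$.
- For $0\le j<k$, the pivot $P_j=\{x_1=jh+b,\ x_d=0\}$ lies between lever $j$ and the top.
- The terminal axis $Y_k=\{x_1=(k-\frac12)h,\ x_d=0\}$ lies between body $k-1$ and the top.

On the axes of index $j$, take a grid of mesh $\min\{h/8,\,20t\,h^{j/k}\}$. When $d=2$, the only axis is a single point. The number $n_j$ of grid points satisfies
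$$t^{-k}h^{k-j}\lesssim n_j\lesssim h^{k-j}.\tag{5.1}$$
The cubes $Q(y,4t)$ centered at the grid points are the *windows*. Let $\Sigma$ be the union of $\Sigma_0$ and the boundaries of all levers, with the windows removed. After cutting along $\Sigma$, the bodies of a device are joined to one another only through its windows.

The first lemma says that the cut body is almost as stiff as the uncut one.

**Lemma 5.1.** *The closed $t$-neighborhood $D$ of $\Sigma$, in the maximum norm of the frame, is removable with constant $\ell^C$. Its envelope lies within distance $Ch$ of $\Sigma_0$.*

*Proof.* Apply Lemma 4.2 with $\varrho\equiv C_1h$ and $G_i=4B_i\setminus\{|x_d|\le2h\}$, where $C_1$ is large. For $i\in I$, choose a cube $Q$ of side $Ch$ that is centered on $\{x_d=0\}$ and has its lateral faces midway between devices. We require that it contain $4B_i$ and two devices adjacent in the $x_1$ direction. Set $\mathcal E=\|e(v)\|_{L^2(Q\setminus D)}$.

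From each body in $Q$, remove the $t$-neighborhood of the plane $\{x_d=0\}$ and of the lever walls. The resulting sets are uniformly Lipschitz domains at scale $h$. On each of them, Korn's inequality gives a rigid motion $\Pi$ such that $f=v-\Pi$ satisfies
$$\|\nabla f\|_{L^2}+h^{-1}\|f\|_{L^2}\lesssim\mathcal E.$$
Extend $f$ to a cube of side $Ch$. The two-dimensional logarithmic Sobolev embedding in the variables $(x_1,x_d)$ gives
$$\|f\|^2_{L^2(\text{$4t$-neighborhood of an axis})}\lesssim t^2(\log h)\,\mathcal E^2 .$$

For a window centered at $y$, the cube $Q(y,3t)$ misses $D$. It overlaps each of the two adjoining bodies in a set of volume comparable to $t^d$. Korn's inequality on this cube compares their rigid motions $\Pi,\Pi'$. Summing over the windows on one axis, and using $\log h\le\ell$,
$$\sum_y|(\Pi-\Pi')(y)|^2\lesssim\ell^C\mathcal E^2 .$$
The maximum of an affine function on an axis is controlled by its quadratic mean on the grid.

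In one device, let $\pi_j$ be the rigid motion of body $j$ minus that of the top. Put $\epsilon_j=\ell^C\mathcal E\,h^{(j-k)/2}$. By (5.1), for $0\le j<k$,
$$\max_{P_j}|\pi_j|+\max_{Y_j}|\pi_j-\pi_{j-1}|\lesssim\epsilon_j,\qquad\max_{Y_k}|\pi_{k-1}|\lesssim\epsilon_k .$$

We claim that $\max_{Y_j}|\pi_{j-1}|\lesssim\epsilon_j$ for $j=k,\dots,0$. The case $j=k$ is known, so assume the claim for $j+1$. The axes $P_j$ and $Y_{j+1}$ are parallel and at distance comparable to $h$. They therefore bound the derivatives of $\pi_j$ along a hyperplane by $C\epsilon_{j+1}/h$. Since $\nabla\pi_j$ is antisymmetric, $|\nabla\pi_j|\lesssim\epsilon_{j+1}/h$. The axis $Y_j$ is a translate of $P_j$ by a distance at most $2b$. Hence
$$\max_{Y_j}|\pi_j|\lesssim\epsilon_j+\frac bh\,\epsilon_{j+1}=2\epsilon_j ,$$
and the claim follows for $j$.

Thus $|\pi_{-1}|\lesssim\epsilon_0=\ell^Ch^{1-d/2}\mathcal E$ on the axes $Y_0$ of two adjacent devices. By the same use of antisymmetry, this bound holds throughout $Q$. Taking $\Pi_i$ to be the rigid motion of the top, we get
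$$\|v-\Pi_i\|_{L^2(G_i)}\lesssim\ell^Ch\,\mathcal E.$$
The cubes $Q$ have bounded overlap, so Lemma 4.2 applies. ∎

The second lemma gives a displacement that opens the slit and strains the devices essentially only at their terminal windows.

**Lemma 5.2.** *There are a compactly supported $w$, locally Lipschitz in $\mathbb R^d\setminus\Sigma$, and a symmetric field $\Xi$ supported in $B(0,Ca)$, with the following properties.*

1. *We have $|\Xi|\lesssim1/a$, $|\nabla\Xi|\lesssim1/(ah)$, and $\int\Xi=a^{d-1}\big(\nu\otimes\nu+O(h/a)\big)$.*
2. *We have $e(w)=\Xi+\Xi_1+\Xi_2$, where $\Xi_1$ is supported in $B(0,Ca)\cap\{|x_d|\le3h\}$ and*
$$\|\Xi_1\|_{L^2}\lesssim\ell^C(a^{d-1}h)^{1/2}\big(a^{-1}+h^{-3/2}\big).$$
3. *The field $\Xi_2$ is supported in the cubes $Q(y,5t)$ around the terminal windows, and $|\Xi_2|\lesssim h^{k/2}$.*

*Proof.* Fix $g_0\in C_0^\infty((-\frac12,\frac12)^{d-1})$ with integral $1$. Take a smooth periodic partition of unity $\{\chi_c\}$ on $\mathbb R^{d-1}$, indexed by $4dh\,\mathbb Z^{d-1}$, with $\chi_c=1$ within maximum distance $dh$ of $c$. Set
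$$g=\sum_cg_0(c/a)\chi_c .$$
Then $g$ is constant near each device, and
$$|\nabla g|\lesssim\frac1a,\qquad|\nabla^2g|\lesssim\frac1{ah},\qquad\int g=a^{d-1}\big(1+O(h/a)\big).$$
Let $\Psi(x_d)$ be a cut-off at scale $a$, equal to $1$ for $x_d\ge-a/2$ and to $0$ for $x_d\le-a$.

Set $w=0$ on the top and $w=g\Psi\nu$ on the base. On lever $j$ of the device at $c$, in coordinates centered at $c$, let $w$ be the rotation about the pivot,
$$w=\vartheta_j\big((x_1-jh-b)\nu-x_d\,\nu_1\big).$$
Here $\nu_1$ is the first vector of the frame. Choose
$$\vartheta_0=-g(c)/b,\qquad\vartheta_j=-\vartheta_{j-1}(h-b)/b .$$
Then the $\nu$-components of $w$ match on every $Y_j$ with $j<k$, and $|\vartheta_j|\lesssim h^{(j-1)/2}$.

Near a window of index $j<k$, the formulas on the two sides differ by at most $Ct\,h^{(j-1)/2}$. Near a terminal window they differ by at most $Ch^{k/2}$. At each window, use a cut-off between $Q(y,4t)$ and $Q(y,5t)$ to replace the formula on one side by that on the other. This makes $w$ continuous off $\Sigma$.

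Let $\Xi_2$ be the strain created at the terminal windows. It satisfies (3). By (5.1), the strain created at the other windows has squared $L^2$ norm at most
$$C\ell^C(a/h)^{d-1}\sum_{j<k}h^{k-j}h^{j-1}\lesssim\ell^Ca^{d-1}h^{-2}.$$

Finally, let $\Xi=\Theta(x_d)\,e(g\Psi\nu)$, where $\Theta$ is a cut-off equal to $1$ for $x_d\le-3h$ and to $0$ for $x_d\ge-2h$. The remaining strain of the base is $O(1/a)$ and lies in $\{|x_d|\le3h\}$, which proves (2). Since $\int_{x_d<0}e(g\Psi\nu)=(\int g)\,\nu\otimes\nu$, property (1) follows. ∎

For a site $x$ and $\nu\in\mathcal N$, let $S$ be the set of sites whose closed unit cell meets $x+\Sigma$. We say that *the defect occurs at $(x,\nu)$* if both of the following hold:

- All sites of $S$ are empty.
- Some choice of states on $S$ makes the configuration perfect near $x$.

The first condition places $x+\Sigma$ in the interior of the holes.

**Lemma 5.3.** *Let $\mathcal G_3$ be the event that, for every $y\in B(0,L)$ and $\nu\in\mathcal N$, the defect occurs at $(x,\nu)$ for some site $x\in B(y,L^{1/2})$. If $c_0$ is small, then $\mathcal G_3$ fails with probability at most $C/L$.*

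*Proof.* The second condition does not depend on the sites of $S$, and it has probability at least $1/2$. Since $\#S\lesssim a^{d-1}=c_0^{d-1}\log L$, the defect occurs with probability at least $L^{-1/4}$ for small $c_0$. This event depends only on the sites of $B(x,4R_2)$. A ball of radius $L^{1/2}/2$ contains at least $L^{3/4}$ disjoint balls of radius $4R_2$ centered at sites. A union bound gives a failure probability at most $CL^d\exp(-L^{1/2})$. ∎

*Proof of Theorem 1.2.* Assume $\mathcal G_1\cap\mathcal G_3$. Normalize $\|\tau\|_{0,L}=1$, so that $\|\tau\|_{0,L/4}\ge1/\lambda$.

*Step 1: the ambient stress.* Let $\rho\approx L^{3/4}$ be dyadic. By averaging, there is $y_*\in B(0,L/3)$ with $\|\tau\|_{y_*,\rho/2}\gtrsim1/\lambda$. By (4.3), the matrix $\bar\sigma=\zeta_\rho*\tau(y_*)$ satisfies $|\bar\sigma|\gtrsim1/\lambda$. Choose $\nu\in\mathcal N$ with
$$|\nu\cdot\bar\sigma\nu|\gtrsim1/\lambda,$$
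and a site $x\in B(y_*,L^{1/2})$ such that the defect occurs at $(x,\nu)$.

Let $\omega'$ be the corresponding perfect configuration. By Lemma 5.1, Lemma 4.4 applies in $U=B(x,R_2)$, with $\Lambda=\ell^C$ and $\Delta\lesssim a^{d-1}h$. Thus
$$\|\tau-\tau_0\|_{L^2(U)}\lesssim\ell^C(a^{d-1}h)^{1/2}.\tag{5.2}$$

For $y\in B(x,Ca)$, we compare the following five quantities in turn:
$$\bar\sigma,\qquad\zeta_\rho*\tau(y),\qquad\zeta_{R_0}*\tau(y),\qquad\zeta_{R_0}*\tau_0(y),\qquad\zeta_{r_0}*\tau_0(y).$$
The first difference is $O(L^{-1/4})$, by (4.6) and the smoothness of $\zeta$. The second is $O(1/N)$, by (4.2) for $u$. The third is $O(1/N)$, by (5.2) and $R_0\ge N^{10}$. The fourth is $O(\lambda^{-2})$, by (4.2) for $u_0$ in $B(y,R_1)$. Hence
$$|\zeta_{r_0}*\tau_0(y)-\bar\sigma|\lesssim\lambda^{-2}\qquad\text{for }y\in B(x,Ca).\tag{5.3}$$

*Step 2: virtual work.* Translate the fields of Lemma 5.2 to $x$. Since $x+\Sigma$ lies inside the holes, $w$ is a test function for $u$. Therefore
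$$\int\tau:\Xi+\int\tau:\Xi_1+\int\tau:\Xi_2=0 .\tag{5.4}$$

In the first term, replace $\tau$ by $\tau_0$ using (5.2). Then replace $\Xi$ by $\zeta_{r_0}*\Xi$ using (4.8), and apply (5.3). This gives
$$\int\tau:\Xi=a^{d-1}\Big\{\nu\cdot\bar\sigma\nu+O\Big(\ell^C(h/a)^{1/2}+\frac{r_0}h+\lambda^{-2}\Big)\Big\}.$$
By (4.8) and (5.2), the $L^2$ norm of $\tau$ on the slab supporting $\Xi_1$ is at most $C\ell^C(a^{d-1}h)^{1/2}$. Hence
$$\Big|\int\tau:\Xi_1\Big|\lesssim\ell^Ca^{d-1}\Big(\frac ha+h^{-1/2}\Big).$$

Recall that $h/a=\lambda^{-K_3}$ and that the exponents of $\ell$ do not depend on $K_3$. For large $K_3$, all the errors are $O(\lambda^{-2}a^{d-1})$. So (5.4) implies
$$\Big|\int\tau:\Xi_2\Big|\gtrsim\frac{a^{d-1}}{\lambda}.$$

The support of $\Xi_2$ is covered by $C\ell^d(a/h)^{d-1}$ unit balls, and $|\Xi_2|\lesssim h^{(d-2)/2}$. One of these balls, $B(y,1)$, therefore satisfies
$$\|\tau\|_{L^2(B(y,1))}\gtrsim\lambda^{-1}\ell^{-d}h^{d/2}\ge\lambda^{-C}N^{\frac d{2(d-1)}} .$$
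We have $y\in B(0,L/2)$. Since $\|\tau\|_{y,r}\ge r^{-d/2}\|\tau\|_{L^2(B(y,1))}$ for $r\ge1$, the theorem follows by rescaling. ∎

*Proof of Corollary 1.3.* Let $|E|=1$. Comparison with $Ex$ gives $\|\tau\|_{0,L}\lesssim1$. By Theorems 1.1 and 1.2, it suffices to prove that $\|\tau\|_{0,L/4}\gtrsim1$ on $\mathcal G_1$.

Let $w=P(u-Ex)$, where $P$ is taken at scale $\lceil N^2\rceil$. The function $Ex+w$ has stress $\tau$ in $B(0,L)$, and $\|e(w)\|_{L^2}\lesssim N^CL^{d/2}$. Take a dyadic $m'\approx L^{1/2}$ and set $w'=\zeta_{m'}*w$. This function is supported in $B'=B(0,L+2m')$. By (3.1), in $B(0,L-4m')$,
$$\widehat A_{m'}(E+e(w'))=\zeta_{m'}*\tau+f,\qquad\|f\|_{L^2}\lesssim N^C(m')^{-\alpha}L^{d/2}.\tag{5.5}$$

Solve $-\operatorname{div}\widehat A_{m'}e(v)=w'$ with $v\in H^2\cap H_0^1(B')$. Let $\chi$ be a cut-off between $B(0,L-8m')$ and $B(0,L-4m')$. The $H^2$ estimate, with the trace and Hardy inequalities, gives
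$$\|\nabla(\chi v)\|_{L^2}\lesssim L\|w'\|_{L^2},\qquad\|\nabla((1-\chi)v)\|_{L^2}\lesssim(m'L)^{1/2}\|w'\|_{L^2}.$$
By (5.5),
$$\|w'\|_{L^2}^2=\int f:e(\chi v)+\int\widehat A_{m'}e(w'):e((1-\chi)v).$$
It follows that $\|w'\|_{L^2}\lesssim L^{1+d/2-c}$ for some $c>0$.

Now average (5.5) against $\zeta_{L/8}$ and integrate by parts in the term containing $w'$. We obtain
$$\zeta_{L/8}*\zeta_{m'}*\tau(0)=\widehat A_{m'}E+o(1).$$
The ellipticity of $\widehat A_{m'}$ gives $\|\tau\|_{0,L/4}\gtrsim1$, as required. ∎
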